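# DEHN FUNCTIONS THAT ARE NOT SUPERADDITIVE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We construct a torsion-free finitely presented group whose Dehn function is polynomially bounded but is not $\simeq$ equivalent to any superadditive function. This disproves a conjecture of Guba and Sapir. We show that the Dehn functions of $G$ and $G*\mathbb Z$ can differ by an almost linear factor, and that a Dehn function can be asymptotically constant on intervals of any prescribed recursive length.

**Introduction.**

The Dehn function $\delta(n)$ of a finitely presented group is the largest number of relators needed to fill a null-homotopic word of length at most $n$. A word of length $ln$ has room for $l$ of the hardest words of length $n$, so one expects $\delta(ln)$ to be at least comparable to $l\,\delta(n)$. A function $f:\mathbb N\to\mathbb N$ is *superadditive* if $f(m+n)\ge f(m)+f(n)$ for all $m,n$. Guba and Sapir [GS] proved that the Dehn function of a non-trivial free product is equivalent to a superadditive function, and conjectured that this holds for every finitely presented group. To my knowledge the conjecture has remained open.

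The question arises in two basic places. Brick's upper bound for the Dehn function of a free product [Bk] involves the superadditive closures of the Dehn functions of the factors. And superadditivity is a hypothesis in the theorem of Sapir, Birget and Rips [SBR] that realises fourth powers of time functions as Dehn functions. Very irregular Dehn functions are known: Olshanskii [Ol] has one that is non-recursive and yet is at most quadratic on long intervals. But oscillation of that kind does not rule out superadditivity.

Our main result is that the conjecture is false.

**Theorem A.** *There is a torsion-free finitely presented group whose Dehn function is bounded above by a polynomial and is not $\simeq$ equivalent to any superadditive function.*

For every finitely presented group $G$ one has $\delta_{G*\mathbb Z}(n)\preceq n\,\delta_G(n)$, since trivial syllables can be deleted one at a time. The conjecture predicts that the factor $n$ is unnecessary. In fact its exponent cannot be lowered.

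**Theorem B.** *For every $\varepsilon\in(0,1)$ there is a finitely presented group $G$, with polynomially bounded Dehn function, such that $\delta_{G*\mathbb Z}(n)\not\preceq n^{1-\varepsilon}\delta_G(n)$.*

Both theorems follow from the existence of Dehn functions with long plateaux.

**Theorem C.** *Let $h:\mathbb N\to\mathbb N$ be a recursive function with $h(n)\ge n$. There are integers $n_1<n_2<\cdots$ and a finite presentation of a torsion-free group with solvable word problem whose Dehn function satisfies*
$$\delta(n_k)\ge h(n_k)\qquad\text{and}\qquad \lim_{k\to\infty}\frac{\delta(h(n_k))}{\delta(n_k)}=1 .$$
*If $h(n)=n^r$ for a positive integer $r$, then $\delta$ can be taken to be polynomially bounded.*

The construction takes the principle of turning distortion into area from Bridson's examples of fractional isoperimetric inequalities [Br], and resembles them in identifying centres. He glues three building blocks along central subgroups, so that a central element can be written in more than one block, and he uses corridors to turn distortion into area. If a stable letter $\tau$ commutes with a subgroup $H$, and $v$ is an injective word representing $g\in H$, then $[v,\tau^l]$ has area at least $l\,d_H(1,g)$ [Br, 3.4]. Each of the $l$ corridors pays for the distortion separately.

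We use an identification of centres to remove this factor $l$. Our hard words are commutators, each of which can be rewritten cheaply in any of three commuting blocks. Every generator commutes with one of the blocks, and the identifications reverse signs, so these words behave as central involutions long before one can afford to prove that they are trivial. They can therefore be gathered together and cancelled in pairs, and each is paid for at most once. The distorted object is a graph rather than a subgroup, which lets us confine the distortion to a sparse set of vertices.

Several other ingredients are borrowed. The subgroup $E$ in Section 2 is of the kind introduced by Stallings [St], and our HNN extensions are a form of Higman's rope trick [Hi]. Moving a central commutator by rewriting it in a commuting factor is the device behind the isoperimetric inequalities for central products in [OS] and [Y]. The auxiliary groups in Section 3 are modelled on those of P. Hall [Ha]. The encoding of counter machine configurations by commutators goes back to Kharlampovich [Kh]; see also [KMS].

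**Section 1: Definitions.**

Fix a finite presentation. If a word $w$ is null-homotopic, then $Area(w)$ is the least $N$ such that $w$ is freely equal to a product of $N$ conjugates of relators and their inverses. Equivalently, it is the least number of 2-cells in a van Kampen diagram for $w$ (see [LS]). The Dehn function is $\delta(n)=\max Area(w)$, the maximum being over null-homotopic words of length $|w|\le n$.

We write $f\preceq g$ if there is an integer $C>0$ with $f(n)\le Cg(Cn+C)+Cn+C$ for all $n$, and $f\simeq g$ if also $g\preceq f$. Up to $\simeq$, the Dehn function depends only on the group.

We say that a word $U$ can be *converted* to $V$ *at cost* $A$ if $Area(UV^{-1})\le A$. Costs add under successive conversions, free reduction costs nothing, and a conversion has the same cost when performed inside a longer word. Our convention for commutators is $[g,g']=gg'g^{-1}g'^{-1}$. We write $\|v\|$ for the $\ell^1$ norm of $v\in\mathbb Z^m$.

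**1.1 Definition.** An *affine graph* $\Omega$ has vertex set $S\times\mathbb Z^m$, where $S$ is finite, and a base vertex $o$. Its edges are specified by finitely many *families* $(p,\alpha,q,\beta)$, where $p,q\in S$ and $\alpha,\beta:\mathbb Z^m\to\mathbb Z^m$ are affine maps. For each *parameter* $v\in\mathbb Z^m$, such a family contributes an edge joining $(p,\alpha(v))$ to $(q,\beta(v))$.

We require $\Omega$ to be connected. We also include the family $(p,\mathrm{id},p,\mathrm{id})$ for every $p\in S$, which only adds a loop at each vertex. The *size* of a vertex $c=(p,v)$ is $|c|=1+\|v\|$, and $d_\Omega$ denotes the path metric.

The distortion that concerns us is the discrepancy between $d_\Omega(c,o)$ and $|c|$. Constants implicit in the notation $O(\cdot)$ may depend on $\Omega$.

*1.2 Remark.* If two vertices of size at most $n$ are joined by an edge of some family, then they are joined by an edge of that family whose parameter has norm $O(n)$. Indeed, the linear part of $(\alpha,\beta):\mathbb Z^m\to\mathbb Z^{2m}$ has a linear section defined on its image.

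**Section 2: The groups $L$, $E$ and $G(\Omega)$.**

Fix an affine graph $\Omega$. Let $t_1,\dots,t_m$ be a basis of $\mathbb Z^m$, and put
$$\widehat L=\mathbb Z^m * F(S\sqcup\{a\}).$$
We write $t^v$ for the word $t_1^{v_1}\cdots t_m^{v_m}$ and $t^{-v}$ for its inverse. Set $a_v=t^vat^{-v}$, and $p_v=t^vpt^{-v}$ for $p\in S$. To each vertex $c=(p,v)$ we associate the word
$$z_c=[a,p_v],$$
which has length $4|c|$. Let $L$ be the quotient of $\widehat L$ by the relations $z_c=1$, for all $c$.

The kernel of the projection $\widehat L\to\mathbb Z^m$ is free on the elements $a_v$ and $p_v$. Since $[a_v,p_{v'}]=t^vz_{(p,v'-v)}t^{-v}$ in $\widehat L$, we have
$$L=\big(F(a_v : v\in\mathbb Z^m)\times F(p_v: p\in S,\ v\in\mathbb Z^m)\big)\rtimes\mathbb Z^m .$$

**2.1 Lemma.** *Let $U$ be a word of length at most $n$ that is trivial in $L$.*

(1) *In $\widehat L$, the word $U$ equals a product of at most $n$ factors $a_v^{\pm1}$, $p_v^{\pm1}$ with $\|v\|\le n$.*

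(2) *This product can be made freely trivial by at most $n^2$ interchanges $YX\mapsto XY$ of adjacent factors. For each interchange there is an equality $YX=XY\,g z_c^{\pm1}g^{-1}$ in $\widehat L$ with $|g|=O(n)$ and $|c|\le 2n+1$.*

*In particular, $U$ is equal in $\widehat L$ to a product of at most $n^2$ conjugates of words $z_c^{\pm1}$.*

*Proof.* For (1), push the letters $t_k^{\pm1}$ to the right, where they cancel. For (2), move every factor $X=a_v^{\pm1}$ to the left of every factor $Y=p_{v'}^{\pm1}$. By the above description of $L$, both halves of the resulting product are freely trivial. The word $Y^{-1}X^{-1}YX$ is a conjugate of $[a_v,p_{v'}]^{\pm1}$ by a word of length $O(n)$, which gives the stated equality with $c=(p,v'-v)$. $\square$

We need a second pair of groups of the same form. Define $\widehat E$ and $E$ in the same way as $\widehat L$ and $L$, with a single letter $y$ in place of $S$, with $b$ in place of $a$, and with $d_1,\dots,d_m$ in place of $t_1,\dots,t_m$. Thus $E$ is the quotient of $\widehat E$ by the relations $[b,y_v]=1$, and Lemma 2.1 applies to it. Let
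$$K=(\mathbb Z^m*\langle y\rangle)\times(\mathbb Z^m*\langle b\rangle),$$
where the two copies of $\mathbb Z^m$ have bases $t'_1,\dots,t'_m$ and $t''_1,\dots,t''_m$.

**2.2 Lemma.** *Setting $d_k=t'_kt''_k$ embeds $E$ in $K$, and the word lengths satisfy $|e|_E\le 2|e|_K$ for all $e\in E$.*

*Proof.* The images of the $y_v$ and of the $b_v$ are free bases for the kernels of the projections of the two factors of $K$ to $\mathbb Z^m$. So $E$ maps isomorphically onto the group of pairs $(g',g'')$ whose coordinates have the same projection $v\in\mathbb Z^m$. Take geodesic words for $g'$ and $g''$, and obtain $U'$ and $U''$ from them by replacing each $t'_k$ or $t''_k$ with $d_k$. Then $U'd^{-v}U''$ represents $(g',g'')$, and $\|v\|\le|U'|$. $\square$

Take three copies $\widehat L_i\to L_i$ of $\widehat L\to L$, indexed by $i\in\mathbb Z/3$, and put
$$\widehat D=K\times\widehat L_1\times\widehat L_2\times\widehat L_3,\qquad D=K\times L_1\times L_2\times L_3 .$$
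We write $z_{c,i}$ for the copy of $z_c$ in the generators of $L_i$. From now on $z_c$ means $z_{c,1}$.

Let $J$ be the finite set of pairs consisting of a family of $\Omega$ and an element of $\mathbb Z/3$. For $j=((p,\alpha,q,\beta),i)\in J$, define $\phi_j:\widehat E\to\widehat L_i\times\widehat L_{i+1}$ by
$$b\mapsto(a,a),\qquad y\mapsto(p_{\alpha(0)},q_{\beta(0)}),\qquad d^v\mapsto(t^{\alpha(v)-\alpha(0)},t^{\beta(v)-\beta(0)}).$$
Then $\phi_j(y_v)=(p_{\alpha(v)},q_{\beta(v)})$. So if $c=(p,\alpha(v))$ and $c'=(q,\beta(v))$ are the ends of the edge with parameter $v$, then
$$\phi_j([b,y_v])=z_{c,i}\,z_{c',i+1}.\tag{$*$}$$

In particular $\phi_j$ induces a homomorphism $E\to L_i\times L_{i+1}$. The map $e\lambda\mapsto e\,\phi_j(e)\lambda$ is therefore an injective homomorphism from $E\times L_{i+2}$ to $D$. We define $G(\Omega)$ to be the multiple HNN extension of $D$ with a stable letter $\tau_j$ realising this map for each $j\in J$. It is torsion-free, because $D$ is.

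**2.3 The presentation $\mathcal P(\Omega)$.**

*Generators:* those of $K,L_1,L_2,L_3$, together with $\tau_j$ for $j\in J$.

*Relations:*

($\mathcal R_1$) the finitely many commutation relations between generators that define $\widehat D$;

($\mathcal R_2$) $\tau_j^{-1}e\,\tau_j=e\,\phi_j(e)$ for $e\in\{d_1,\dots,d_m,y,b\}$, where $d_k$ abbreviates $t'_kt''_k$ and a word is fixed for each $\phi_j(e)$;

($\mathcal R_3$) $\tau_j^{-1}g\,\tau_j=g$ for each generator $g$ of $L_{i+2}$, where $i$ is the second entry of $j$;

($\mathcal R_4$) $z_o=1$.

These relations hold in $G(\Omega)$, and we shall see in (4.4) that they define it. All areas and costs are measured in $\mathcal P(\Omega)$. Since $\widehat D$ is a direct product of free products of free abelian groups, a word of length $n$ that is trivial in $\widehat D$ has area $O(n^2)$.

Let $\mathcal Y_j$ be the alphabet consisting of $d_1,\dots,d_m,y,b$ and the generators of $L_{i+2}$. Given a word $V$ over $\mathcal Y_j$, let $V_E$ be obtained by deleting the letters of $L_{i+2}$, and let $V^j$ be obtained by substituting $e\,\phi_j(e)$ for each generator $e$ of $E$. Then $\tau_j^{-1}V\tau_j$ can be converted to $V^j$ at cost $|V|$, and
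$$V^j=V\phi_j(V_E)\quad\text{in }\widehat D.\tag{$**$}$$

**2.4 Proposition.** *Let $c,c'$ be vertices of size at most $n$. Each of the following conversions can be made at cost $O(n^2)$:*

(1) *$z_{c,i}^{\pm1}$ to $z_c$, and $z_c^2$ to the empty word;*

(2) *$z_c\,g$ to $g\,z_c$, where $g$ is any generator or the inverse of one;*

(3) *$z_c$ to $z_{c'}$, if $c$ and $c'$ are adjacent.*

*Proof.* Suppose that $c=(p,\alpha(v))$ and $c'=(q,\beta(v))$ for some family. By (1.2) we may assume $\|v\|=O(n)$. Let $j$ consist of this family and any $i$. The word $V=[b,y_v]$ has length $O(n)$ and is trivial in $K$. Hence $V$, and therefore $V^j$, has area $O(n^2)$. By $(*)$ and $(**)$ we have $V^j=z_{c,i}z_{c',i+1}$ in $\widehat D$, so
$$Area(z_{c,i}\,z_{c',i+1})=O(n^2).$$

Applying this to the loop at $c$, we can convert $z_{c,i}$ to $z_{c,i+1}^{-1}$ at cost $O(n^2)$, for each $i$. Three such conversions take $z_{c,i}$ to its own inverse. This proves (1), and (3) follows from (1) and the displayed estimate.

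For (2), there is an index $i$ such that $g$ commutes with every generator of $L_i$ by a relation in $\mathcal R_1$ or $\mathcal R_3$. Convert $z_c$ to $z_{c,i}$, move $g$ across it at cost $O(n)$, and convert back. $\square$

Since $\Omega$ is connected, (3) and $\mathcal R_4$ show that every $z_c$ is null-homotopic.

**Section 3: Lower bounds and distortion.**

Although $z_c$ is cheap to move, filling it requires a path from $c$ to the base vertex.

**3.1 Proposition.** *For every vertex $c$ of $\Omega$ we have $Area(z_c)\ge d_\Omega(c,o)^{1/2}$.*

We shall test diagrams against groups obtained by identifying central subgroups of three nilpotent-by-abelian groups.

**3.2 Lemma.** *For every function $\chi:S\times\mathbb Z^m\to\mathbb Z/2$ there are a group $H$, an element $\zeta\in H$ of order $2$, and a homomorphism $\theta:\widehat D\to H$ such that $\theta(z_{c,i})=\zeta^{\chi(c)}$ for all $c$ and $i$.*

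*Proof.* For finitely supported functions $\xi:\mathbb Z^m\to\mathbb Z/2$ and $\eta:S\times\mathbb Z^m\to\mathbb Z/2$, put
$$\langle\xi,\eta\rangle=\sum_{v,p,v'}\xi(v)\,\eta(p,v')\,\chi(p,v'-v).$$
The triples $(\xi,\eta,s)$ with $s\in\mathbb Z/2$ form a group $N$ under the product
$$(\xi,\eta,s)(\xi',\eta',s')=(\xi+\xi',\ \eta+\eta',\ s+s'+\langle\xi,\eta'\rangle).$$
The pairing is invariant under translation, so $\mathbb Z^m$ acts on $N$ by translating supports. The involution $(0,0,1)$ is central in $N\rtimes\mathbb Z^m$.

Map $\widehat L$ to $N\rtimes\mathbb Z^m$ by the identity on $\mathbb Z^m$, sending $a$ to $(\mathbf 1_0,0,0)$ and $p$ to $(0,\mathbf 1_{(p,0)},0)$. Then $z_c$ goes to $(0,0,\chi(c))$. Let $H$ be the quotient of $(N\rtimes\mathbb Z^m)^3$ that identifies the three copies of $(0,0,1)$, and let $\zeta$ be their common image. Let $\theta$ kill $K$ and map $\widehat L_i$ to the $i$-th factor. $\square$

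**Proof of Proposition 3.1.** Let $\Delta$ be a van Kampen diagram for $z_c$ with $A=Area(z_c)$ 2-cells. The cells of types $\mathcal R_2$ and $\mathcal R_3$ join up along their $\tau_j$-edges into corridors, as in [Br, §3]. No stable letter occurs on $\partial\Delta$, so every corridor closes up into an annulus. The core curves of these annuli are disjoint simple closed curves in the plane.

Consider a $\tau_j$-annulus with $l$ cells. Its sides are labelled $V$ and $V^j$, where $V$ is a word of length $l$ over $\mathcal Y_j$. The word $V$ labels a loop in $\Delta$, so it is null-homotopic. Deleting all letters except those of $K$ sends each relator to a word that is trivial in $K$. Hence $V_E$ is trivial in $K$, and so in $E$ by (2.2).

By (2.1), $V_E$ is equal in $\widehat E$ to a product of at most $l^2$ conjugates of words $[b,y_v]^{\pm1}$. For each $v$ that occurs in this product, *mark* the edge of $\Omega$ with parameter $v$ in the family of $j$. Do this for every annulus. Since distinct annuli have no 2-cell in common, at most $A^2$ edges are marked. It suffices to show that $c$ is joined to $o$ by marked edges.

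Suppose not. Let $\chi$ be the indicator function of the set of vertices that can be reached from $c$ along marked edges, and take $\theta$ as in (3.2). Since $\chi(o)=0$, the map $\theta$ kills the relator $\mathcal R_4$ as well as the relators $\mathcal R_1$. The function $\chi$ takes equal values at the two ends of a marked edge, so $(*)$ gives $\theta\phi_j(V_E)=1$ for every annulus. By $(**)$, it follows that
$$\theta(V)=\theta(V^j).$$

Removing the annuli cuts $\Delta$ into planar regions whose cells have types $\mathcal R_1$ and $\mathcal R_4$. The outer boundary label of each region is a product of conjugates of such relators and of its inner boundary labels. So if $\theta$ kills the inner labels, it kills the outer one. By the last display, if $\theta$ kills one side of an annulus, it kills the other. Working outwards from the innermost regions, we conclude that $\theta(z_c)=1$. But $\theta(z_c)=\zeta\ne1$. $\square$

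**Section 4: Upper bounds.**

We now show that, apart from a polynomial of fixed degree, the words $z_c$ account for all of the area.

**4.1 Proposition.** *A word of length at most $n$ that represents the identity in $G(\Omega)$ can be converted, at cost $O(n^7)$, to a product of $O(n^3)$ words $z_c$ with $|c|=O(n)$.*

We make no attempt to optimise the exponents. What matters is that they do not depend on $\Omega$.

**Step 1:** *Words without stable letters.*

**4.2 Lemma.** *A word of length at most $n$ in the generators of $D$ that is trivial in $D$ can be converted, at cost $O(n^6)$, to a product of $O(n^2)$ words $z_c$ with $|c|=O(n)$.*

*Proof.* At cost $O(n^2)$, separate the word into its four coordinates and delete the one in $K$. Replace each of the other three by the product given by 2.1(1). The new word has length $O(n^2)$, so this costs $O(n^4)$.

Now carry out the $O(n^2)$ interchanges of 2.1(2). Each costs $O(n^2)$ and creates a subword $gz_{c,i}^{\pm1}g^{-1}$ with $|g|,|c|=O(n)$. Before the next interchange, use (2.4) to convert $z_{c,i}^{\pm1}$ to $z_c$ and move it to the right until it joins the words $z_{c'}$ already collected there. Then cancel $gg^{-1}$. The word $z_c$ passes $O(n^2)$ letters, at total cost $O(n^4)$. After the last interchange, everything to the left of the collected words is freely trivial. $\square$

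**Step 2:** *The subgroup $D$ is undistorted.*

By (2.2) there is a constant $\kappa\ge1$ such that, for all $j\in J$ and $e\in E$, both coordinates of $\phi_j(e)$ have length at most $\kappa|e|_K$.

**4.3 Lemma.** *If a word $W$ of length $n$ in the generators of $G(\Omega)$ represents $(k,\lambda_1,\lambda_2,\lambda_3)\in D$, then $|k|_K\le n$ and $|\lambda_i|_{L_i}\le\kappa n$ for each $i$.*

*Proof.* We use induction on $n$, the case $n\le1$ being clear. If $W$ is a concatenation of two shorter words representing elements of $D$, we add the bounds for them.

Otherwise the closed path traced by $W$ in the Bass–Serre tree meets the base vertex only at its ends. Thus $W=\tau_j^{\mp1}W'\tau_j^{\pm1}$, where $W'$ represents an element of the appropriate associated subgroup. Let $i$ be the second entry of $j$. Then $W$ and $W'$ have the same coordinates in $K$ and in $L_{i+2}$, so these are bounded by induction. Moreover $k\in E$, and the remaining two coordinates of $W$ are either trivial or are those of $\phi_j(k)$. They therefore have length at most $\kappa n$. $\square$

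**Step 3:** *Removing the stable letters.*

**Proof of Proposition 4.1.** Let $w$ be the given word. We convert it in stages to words of the form $w'Z$. Here $Z$ is a product of words $z_c$ with $|c|=O(n)$, and $w'$ is obtained from $w$ by replacing some disjoint subwords that represent elements of $D$ with geodesics for the same elements in the generators of $D$. By (4.3), $|w'|=O(n)$ uniformly over all stages. Initially $w'=w$ and $Z$ is empty.

Suppose that $w'$ contains a stable letter. By Britton's lemma it has a subword $\tau_j^{-1}U\tau_j$ or $\tau_jU\tau_j^{-1}$, where $U$ has no stable letters and represents an element of the appropriate associated subgroup. By (2.2) there is a word $V$ over $\mathcal Y_j$, of length $O(n)$, such that $U=V$ in $D$ in the first case and $U=V^j$ in $D$ in the second. We make three changes:

(i) replace $U$ by $V$ or $V^j$, as appropriate;

(ii) remove the two stable letters, at cost $|V|$;

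(iii) replace the resulting word $V^j$ or $V$ by a geodesic in $D$.

By (4.2), each of (i) and (iii) can be done at cost $O(n^6)$, provided that we insert a product of $O(n^2)$ words $z_c$, with $|c|=O(n)$, immediately after the new subword. We move these words to the right, past $O(n)$ letters, and absorb them into $Z$. By 2.4(2) this costs $O(n^5)$.

After at most $n/2$ stages no stable letters remain, and a final application of (4.2) disposes of $w'$. The total cost is $O(n^7)$, and $Z$ has $O(n^3)$ factors. $\square$

Since every $z_c$ is null-homotopic in $\mathcal P(\Omega)$, we obtain:

**4.4 Corollary.** *$\mathcal P(\Omega)$ is a finite presentation of $G(\Omega)$.*

**Section 5: Affine graphs with controlled distortion.**

We next construct graphs in which every vertex is close either to $o$ or to a member of a one-parameter family of vertices $c_x$, and in which we can prescribe which $c_x$ are far from $o$.

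A *counter program* has finitely many registers and finitely many states. Each non-terminal state $q$ carries an instruction of one of two kinds:

- an *increment*: add $1$ to register $r$ and go to state $q'$;
- a *test*: if register $r$ is positive, subtract $1$ from it and go to $q'$; otherwise go to $q''$.

Every recursive function $\mathbb N\to\mathbb N$ is computed by such a program [Mi]. The instructions also make sense when registers hold negative integers, and we allow this.

Let $M$ be a counter program with a single terminal state $\mathsf{halt}$. Its input $x\in\mathbb Z$ is placed in register $1$, and its other registers start at $0$. Assume that for every $x\in\mathbb Z$ it halts, after $T(x)\ge1$ steps.

We modify $M$ so that it stops quickly from *every* configuration. Add a register $0$, which no instruction touches, another register called the *clock*, and a terminal state $\mathsf{abort}$. In front of each instruction of $M$, insert a test of the clock which proceeds to that instruction if the clock is positive and goes to $\mathsf{abort}$ otherwise. Call the new program $M^+$ and its initial state $\mathsf{start}$. From any configuration in which the clock reads $l$, it reaches a terminal state within $2|l|+2$ steps.

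**5.1 The graph $\Omega_M$.** Let $S$ consist of the states of $M^+$, together with a new symbol $\hat q$ for each state $q$ that carries a test. We write vertices as $(q,\rho,s)$, where $\rho$ is the vector of register contents and $s\in\mathbb Z$ is one further coordinate. Let $e_r$ be the basis vector of register $r$, and put
$$o=(\mathsf{halt},0,0),\qquad c_x=(\mathsf{abort},xe_0,0).$$
Besides the loops required in (1.1), there are the following edges. The arrows are only for use in the next proof.

(a) For an increment at $q$:
$$(q,\rho,s)\to(q',\rho+e_r,0).$$

(b) For a test at $q$:
$$(q,\rho,s)\to(\hat q,\rho,\rho_r-1),$$
$$(\hat q,\rho,2s)\to(\hat q,\rho,s),\qquad(\hat q,\rho,2s+1)\to(\hat q,\rho,s),$$
$$(\hat q,\rho,0)\to(q',\rho-e_r,0),\qquad(\hat q,\rho,-1)\to(q'',\rho,0).$$

(c) At the terminal states:
$$(\mathsf{halt},\rho,s)\to o,\qquad(\mathsf{abort},\rho,s)\to c_{\rho_0}.$$

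(d) For all $x,l\in\mathbb Z$, an edge joining $c_x$ to
$$\sigma(x,l):=(\mathsf{start},\ xe_0+xe_1+le_{\rm clock},\ 0).$$

These form finitely many affine families. The edges (b) carry out a test by repeated halving: iterating $s\mapsto\lfloor s/2\rfloor$ leads to $0$ if $s\ge0$, and to $-1$ if $s<0$.

**5.2 Lemma.**

(1) *Every vertex of size at most $n$ is joined to $o$, or to some $c_x$ with $|x|\le n$, by a path of length $O(n^2)$ whose vertices have size $O(n)$.*

(2) *With $n=|x|+T(x)$, the vertex $c_x$ is joined to $o$ by a path of length $O(n^2)$ whose vertices have size $O(n)$. In particular, $\Omega_M$ is connected.*

(3) $d_{\Omega_M}(c_x,o)\ge T(x)$.

*Proof.* Discard all loops. Then $o$ and the $c_x$ have no outgoing arrow, and every other vertex has exactly one. Following the arrows simulates $M^+$. Starting from a vertex of size at most $n$, there are $O(n)$ steps to simulate. Each changes one register by at most $1$ and takes $O(\log(n+1))$ edges. The last coordinate is only ever halved or reset to $0$ or $\rho_r-1$, so all sizes remain $O(n)$. This proves (1). It also shows that the edges (a)–(c) form a forest, with one tree rooted at $o$ and one rooted at each $c_x$.

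The vertex $\sigma(x,l)$ lies in the tree of $o$ if and only if $l\ge T(x)$, and in that case its depth in this tree is at least $T(x)$. For (2), go from $c_x$ to $\sigma(x,T(x))$ and follow the arrows.

For (3), take a shortest path from $c_x$ to $o$. Register $0$ is unchanged along edges that are not incident to $o$, so it reads $x$ until the final vertex. The path must use an edge of type (d), and after the last such edge it stays in the tree of $o$. That part of the path runs from some $\sigma(x,l)$ to $o$, so it has length at least $T(x)$. $\square$

Put $w_x=z_{c_x}$. This word has length $4|x|+4$. The essential point of the next theorem is that each $Area(w_x)$ enters the upper bound with coefficient one.

**5.3 Theorem.** *There is a constant $C$ such that, in the presentation $\mathcal P(\Omega_M)$,*
$$T(x)^{1/2}\le Area(w_x)\le C\,(|x|+T(x))^4\qquad\text{for all }x\in\mathbb Z,$$
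*and*
$$\delta(n)\le Cn^7+\sum_{|x|\le Cn}Area(w_x)\qquad\text{for all }n\ge1 .$$

*Proof.* The lower bound on $Area(w_x)$ follows from (3.1) and 5.2(3). For the upper bound, apply 2.4(3) along the path in 5.2(2), and then apply $\mathcal R_4$.

Let $w$ be a null-homotopic word of length at most $n$. By (4.1) we can convert it, at cost $O(n^7)$, to a product of $O(n^3)$ words $z_c$ with $|c|=O(n)$. By 5.2(1), 2.4(3) and $\mathcal R_4$, each factor can be converted at cost $O(n^4)$ either to the empty word or to some $w_x$ with $|x|=O(n)$.

We process the resulting product from left to right, maintaining a prefix whose factors $w_x$ are distinct. This prefix has $O(n)$ factors, and hence $O(n^2)$ letters. If the next factor does not occur in the prefix, we append it. If it does, we move it back to its earlier occurrence by 2.4(2) and cancel the pair by 2.4(1), at cost $O(n^4)$.

Thus, at total cost $O(n^7)$, we have converted $w$ to a product of distinct words $w_x$ with $|x|=O(n)$. We fill each of these once. $\square$

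**Section 6: The proof of Theorem C.**

We choose $M$ to be very slow on a sparse set of inputs and fast on all the others.

Let $M_0$ be a counter program which, on input $x\ge1$, computes $(x\,h(4x+4))^{14}$ in an initially empty register. Registers grow by at most $1$ at each step, so its running time satisfies
$$T_0(x)\ge(x\,h(4x+4))^{14}.$$
If $h(n)=n^r$, we multiply by repeated addition, so that $T_0$ is polynomially bounded.

The function $T_0$ is recursive. So in the same way there is a program $M_1$ that halts on every input $x\ge1$, with running time $T_1(x)\ge(x+T_0(x))^5$. Define
$$x_1=2,\qquad x_{k+1}=T_1(x_k).$$

A counter program can decide whether a given $x\ge1$ belongs to this sequence in $O(x\log(x+1))$ steps, as follows. Having found $x_k\le x$, it compares $x_k$ with $x$. If they differ, it runs $M_1$ on $x_k$ while counting steps, and gives up if the count exceeds $x$. If it has not given up, the count is $x_{k+1}$ and it begins a new round. Each round takes $O(x)$ steps, including the copying and clearing of registers. There are $O(\log(x+1))$ rounds, because $x_{k+1}\ge2x_k$.

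Let $M$ halt at once if $x\le0$. Otherwise it performs the above test, runs $M_0$ on $x$ if $x$ is one of the $x_k$, and halts. Then
$$T(x)=O(1+|x|^{3/2})\ \text{ if }x\notin\{x_1,x_2,\dots\},\qquad T_0(x_k)\le T(x_k)=O(T_0(x_k)).$$

Consider the presentation $\mathcal P(\Omega_M)$ of the torsion-free group $G(\Omega_M)$. By (5.3) its Dehn function $\delta$ has a recursive upper bound, so the word problem is solvable. If $h(n)=n^r$, this upper bound is polynomial.

Put $n_k=4x_k+4$ and $A_k=Area(w_{x_k})$. Since $|w_{x_k}|=n_k$, Theorem 5.3 gives
$$\delta(n_k)\ge A_k\ge\big(x_k\,h(n_k)\big)^7.\tag{1}$$
In particular $\delta(n_k)\ge h(n_k)$. It also gives $A_i=O(T_0(x_i)^4)=O(x_{i+1})$, and therefore
$$\sum_{i<k}A_i=O(x_k).\tag{2}$$

Now apply the second inequality of (5.3) with $n=h(n_k)$. The integers $x$ with $|x|\le Cn$ that are not in our sequence contribute $O(n^6)$ each, and hence $O(n^7)$ in all. For large $k$ we have $x_{k+1}\ge x_k\,h(n_k)>Cn$, so the only members of the sequence that can contribute are $x_1,\dots,x_k$. Using (2) and then (1), we obtain
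$$\delta(h(n_k))\le O\big(h(n_k)^7\big)+O(x_k)+A_k=(1+o(1))\,A_k .$$
Since $A_k\le\delta(n_k)\le\delta(h(n_k))$, the theorem follows. $\square$

**Section 7: Superadditivity and free products.**

**Proof of Theorem A.** Take the group given by Theorem C for $h(n)=n^2$, and suppose that $\delta\simeq f$ with $f$ superadditive. Then $l\,f(n)\le f(ln)$ for all $l,n\ge1$. Combining this with $\delta\preceq f\preceq\delta$ and the monotonicity of $\delta$, we find an integer $C$ such that
$$l\,\delta(n)\le C\,\delta(Cln)+Cln\qquad\text{for all }l,n\ge1 .$$
Put $n=n_k$ and $l=\lfloor n_k/C\rfloor$. For large $k$ this gives
$$l\,\delta(n_k)\le C\,\delta(n_k^2)+n_k^2\le(2C+1)\,\delta(n_k),$$
which is impossible, since $l\to\infty$. $\square$

In a free product, copies of a hard word can be kept from cancelling. The following is a form of the estimate of Guba and Sapir [GS]; we include the short proof.

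**7.1 Lemma.** *Let $\delta$ and $\delta_*$ be the Dehn functions of the finite presentations $\langle\mathcal A\mid\mathcal R\rangle$ and $\langle\mathcal A,u\mid\mathcal R\rangle$. Then $\delta_*(l(n+2))\ge l\,\delta(n)$ for all $l,n\ge1$.*

*Proof.* Choose a word $w$ over $\mathcal A$ of length at most $n$ and area $\delta(n)$. The word $W=\prod_{i=0}^{l-1}u^iwu^{-i}$ is freely equal to $(wu)^lu^{-l}$, which has length at most $l(n+2)$.

The words with exponent sum zero in $u$ form the free product of the groups $F_i=u^iF(\mathcal A)u^{-i}$, for $i\in\mathbb Z$. Express $W$ as a product of conjugates $gr^{\pm1}g^{-1}$ of relators, and assign to each factor the exponent sum of $u$ in $g$. The retraction onto $F_i$ kills every factor not assigned to $i$. For $0\le i<l$ it sends $W$ to $u^iwu^{-i}$, so at least $\delta(n)$ factors are assigned to $i$. $\square$

**Proof of Theorem B.** Choose an integer $r>1/\varepsilon$, and take the group $G$ given by Theorem C for $h(n)=n^r$. Let $\delta_*$ be the Dehn function of $G*\mathbb Z$, presented as in (7.1). If $\delta_*(n)\preceq n^{1-\varepsilon}\delta(n)$, then there is an integer $C$ such that
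$$\delta_*(N)\le CN^{1-\varepsilon}\delta(CN)+CN\qquad\text{for all }N\ge1 .$$
Put $l=\lfloor n_k^r/(C(n_k+2))\rfloor$ and $N=l(n_k+2)$, so that $CN\le n_k^r$. By (7.1), for large $k$,
$$l\,\delta(n_k)\le C\,n_k^{r(1-\varepsilon)}\delta(n_k^r)+n_k^r\le\big(2C\,n_k^{r-r\varepsilon}+1\big)\,\delta(n_k).$$
But $l$ grows like $n_k^{r-1}$, and $r\varepsilon>1$. This is a contradiction. $\square$
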